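\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\MO}{\mathcal O}
\newcommand{\MS}{\mathcal S}
\newcommand{\MB}{\mathcal B}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Rigid curves in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth curve in projective space is called rigid if all nearby curves are projectively equivalent to it. The rigid curve conjecture of Harris and Morrison predicts that the rational normal curves are the only nondegenerate rigid curves. We disprove it in every characteristic. Over the complex numbers, for each $d\geq 5$ an unramified abelian cover of the Fermat curve of degree $d$ is rigid in $\PP^{3d-1}$. Moreover, a single projective space may contain rigid curves of arbitrarily large genus.
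\end{abstract}

\maketitle

\section*{Introduction}

The usual way to show that a curve in projective space moves is to count parameters. Let $K$ be an algebraically closed field, and let $C\subset\PP^r$ be a smooth, connected, nondegenerate curve of degree $\delta$ and genus $g$, with normal bundle $N_C$. Each component of the Hilbert scheme through $C$ has dimension at least
\[
\chi(N_C)=(r+1)\delta-(r-3)(g-1).
\]
If $r\geq4$ and $g$ is large compared with $\delta$, this bound says nothing. One is led to ask whether a curve of positive genus must have any deformations besides its translates under $\PGL_{r+1}$.

\medskip
{\it\noindent Rigid curves.} The curve $C$ is called {\em rigid} if its $\PGL_{r+1}$-orbit is open in the Hilbert scheme. We call it {\em infinitesimally rigid} if each section of $N_C$ is induced by a linear vector field $\sum c_{ij}z_i\,\partial/\partial z_j$. Infinitesimally rigid curves are rigid, and the rational normal curves are examples. The {\em rigid curve conjecture} of Harris and Morrison \cite[Section 1.E]{HM} says that there are no other rigid curves. A companion conjecture says that for $g>0$ no component of the Hilbert scheme of smooth nondegenerate curves is {\em rigid in moduli}, that is, maps to a single point of $\mathcal M_g$, see \cite{KKL}.

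For $r=3$ the first conjecture follows from the above bound. Keem, Kim and Lopez \cite{KKL} proved the second one for $r=3$, and for $r\geq 4$ in a restricted range of degrees and genera. Vakil \cite{V} showed that Hilbert schemes of smooth curves have arbitrarily bad singularities. His theorem describes these schemes only up to smooth factors, and so it does not produce rigid curves. To our knowledge no rigid curve of positive genus has been known.

\medskip
{\it\noindent Graded deformations.} Our method resembles, and Lemma~\ref{glue} is modelled on, the way in which Altmann, Bigdeli, Herzog and Lu \cite{ABHL}, building on \cite{AC}, find rigid Stanley--Reisner rings. They split the module $T^1$ according to the characters of the torus and treat one degree at a time. In a fixed degree a deformation consists of local data which have to agree on overlaps. When there are enough overlaps the data are constant, and the deformation is a change of coordinates.

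No torus acts on a curve of genus at least two, but a large finite group $G$ of diagonal matrices can serve the same purpose. We choose $C$ so that $C/G$ is a Fermat curve $F$. The relevant graded pieces of $H^0(N_C)$ are then spaces of homomorphisms from a bundle of monomial syzygies to line bundles on $F$. These syzygies are indexed by the edges of a cycle running around a triangle, and comparing the three sides forces a homomorphism to be constant up to a factor.

Decomposing deformations of abelian covers by characters is a familiar tool for surfaces, see Pardini \cite{P}, and Bauer and Catanese \cite{BC} used it to find rigid surfaces. The group of divisor classes which defines our first family of covers was determined by Rohrlich \cite{R}.

\medskip
{\it\noindent Description of contents.} In Section~\ref{fermat} we study logarithmic forms on the Fermat curve $F$ of degree $d$ with poles at its $3d$ cusps. The main point is Proposition~\ref{key}, which describes the homomorphisms from their syzygy bundle to any line bundle of degree at most zero.

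In Section~\ref{covers} we attach to a lattice of divisors supported at the cusps an abelian cover of $F$, together with a projective embedding. Proposition~\ref{normal} relates its normal bundle to the syzygy bundle.

The rigid curves are obtained in Section~\ref{rigid}. In Theorem~\ref{main} we consider the smallest unramified abelian cover of $F$ on which the fibres over the cusps become linearly equivalent. These fibres embed the cover in $\PP^{3d-1}$, and we show that it is infinitesimally rigid if $d\geq5$ and $d\binom d2\neq 0$ in $K$. In Theorem~\ref{infinite} we use ramified covers to show that, for infinitely many $r$, the space $\PP^r$ contains infinitesimally rigid curves of arbitrarily large genus. Thus both conjectures fail over every algebraically closed field, and they cannot be repaired by allowing finitely many exceptions for each $r$, see Corollary~\ref{final}. Our smallest example lies in $\PP^{14}$. We do not determine the least possible $r$.

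\section{Cusps and syzygies on Fermat curves}
\label{fermat}

Throughout the paper $d\geq5$ is an integer which is invertible in $K$, and $F\subset\PP^2$ is the curve $x^d+y^d+z^d=0$. We write $\MO(j)$ for $\MO_F(j)$. Each section of $\MO(j)$ is the restriction of a form of degree $j$.

\bigskip
\noindent
{\it Linear series of small degree.} The first lemma holds for any smooth plane curve. It belongs to the classical theory of linear series on such curves (compare \cite{GR}), and we include the short proof.

\begin{Lemma}
\label{plane}
Let $h\geq1$ be an integer with $d>(h+1)^2$.
\begin{enumerate}
\item[(a)] Each globally generated line bundle $B$ on $F$ with $\deg B\leq hd$ admits a non-zero homomorphism to $\MO(h)$.
\item[(b)] Each line bundle $E$ on $F$ with $\deg E\leq0$ has a non-zero rational section $\theta$ such that $H^0(E(h))\subseteq\theta H^0(\MO(h))$.
\end{enumerate}
\end{Lemma}

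\begin{proof}
(a) Choose non-zero sections $s_0,s_1$ of $B$ without a common zero. Since $d>4h$, we have $\binom{d-h+1}{2}>hd$. Hence some non-zero form of degree $d-h-1$ vanishes on the divisor of $s_0$. Therefore the least $j\geq0$ for which there is a non-zero homomorphism $t\colon B\to\MO(j)$ satisfies $j\leq d-h-1$.

The sections $t(s_0)$ and $t(s_1)$ are given by forms $g_0,g_1$ of degree $j$. If these had a common factor $g$ of positive degree, then $t/g$ would be regular, against the choice of $j$. The zero divisor of $t$ is a subscheme of $\{g_0=g_1=0\}$, so B\'ezout's theorem gives $jd-\deg B\leq j^2$. Thus $j(d-j)\leq hd$. For $h+1\leq j\leq d-h-1$ we would have $j(d-j)\geq(h+1)(d-h-1)>hd$. Hence $j\leq h$, and the assertion follows.

(b) We may assume $H^0(E(h))\neq0$. Apply (a) to the subsheaf $B$ of $E(h)$ generated by the global sections. A non-zero homomorphism $B\to\MO(h)$ is a rational section of $E^{-1}$, and we let $\theta$ be its inverse.
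\end{proof}

\bigskip
\noindent
{\it Cusps.} The $3d$ points of $F$ with $xyz=0$ are called {\em cusps}. They form the set $Z=Z_x\cup Z_y\cup Z_z$, where
\[
Z_x=\{(0:\varepsilon:1)\},\qquad Z_y=\{(1:0:\varepsilon)\},\qquad Z_z=\{(\varepsilon:1:0)\},
\]
and $\varepsilon$ runs over the roots of $\varepsilon^d=-1$. We identify these sets with reduced divisors. For a cusp $p$ we denote the corresponding root by $\varepsilon_p$, and we let $\ell_p$ be $y-\varepsilon_pz$, $z-\varepsilon_px$ or $x-\varepsilon_py$, respectively. The divisor of $\ell_p$ on $F$ is $dp$. In particular $dp\sim dq$ for any two cusps. We will need the converse.

\begin{Lemma}
\label{flex}
Assume that $\binom d2\neq0$ in $K$. If $p\neq q$ are points of $F$ with $dp\sim dq$, then $p$ and $q$ are cusps.
\end{Lemma}

\begin{proof}
The line bundle $\MO_F(dp)$ is globally generated of degree $d$. By Lemma~\ref{plane}(a) it is isomorphic to $\MO(1)$, so some line meets $F$ only in $p$. Let $\lambda_1,\lambda_2,\lambda_3$ be the restrictions of $x,y,z$ to this line. Then $\lambda_1^d+\lambda_2^d+\lambda_3^d=\lambda^d$, where $\lambda\neq0$ is a linear form vanishing at $p$. If $p$ is not a cusp, no $\lambda_i$ is proportional to $\lambda$.

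However, the $d$th powers of four pairwise non-proportional binary linear forms are linearly independent. Indeed, we may take the forms to be $s$, $t$, $s+t$, $s+ct$ with $c\neq0,1$, and compare the coefficients of $s^{d-1}t$ and $s^{d-2}t^2$. Hence $p$ is a cusp, and by symmetry so is $q$.
\end{proof}

\bigskip
\noindent
{\it Logarithmic forms.} The expression
\[
\eta=\frac{\dlog(z/y)}{x^d}=\frac{\dlog(x/z)}{y^d}=\frac{\dlog(y/x)}{z^d}
\]
is the standard generator of $\Omega_F(3-d)$ divided by $xyz$. We use multiplication by $\eta$ to identify $\MO(d)$ with $\Omega_F(Z)$. For $m\in K^Z$ with $\sum_pm_p=0$ we set
\[
\omega_m=\frac1d\sum_{p\in Z}m_p\dlog\ell_p\in H^0(\Omega_F(Z)).
\]
The residue of $\omega_m$ at $p$ is $m_p$, so the linear map $m\mapsto\omega_m$ is injective.

For $I\subseteq\{1,\ldots,d-1\}$ let $W_I\subseteq H^0(\MO(d))$ be the span of the monomials
\begin{equation}
\label{monomials}
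x^d,\ y^d,\ z^d\qquad\text{and}\qquad y^{d-i}z^i,\ z^{d-i}x^i,\ x^{d-i}y^i\quad(i\in I).
\end{equation}
The only linear relation among them is the equation of $F$. Thus $\dim W_I=3|I|+2$.

\begin{Lemma}
\label{forms}
Let $m\in K^Z$ with $\sum_pm_p=0$. Suppose that for each $i\notin I$ with $0<i<d$ the sum of $m_p\varepsilon_p^i$ over each of the sets $Z_x,Z_y,Z_z$ is zero. Then $\omega_m\in W_I$.
\end{Lemma}

\begin{proof}
For $p\in Z_x$ we have
\[
\dlog\frac{\ell_p}{z}=\frac{y}{y-\varepsilon_pz}\dlog\frac yz=\frac{y(y^d+z^d)}{y-\varepsilon_pz}\,\eta=\sum_{i=0}^{d-1}\varepsilon_p^i\,y^{d-i}z^i\,\eta .
\]
Cyclic permutation of $x,y,z$ gives the formulas for $Z_y$ and $Z_z$. The form $\omega_m$ is the combination of these $3d$ forms with coefficients $m_p/d$, plus a combination of $\dlog(x/z)$ and $\dlog(y/z)$. The last two forms belong to $W_\emptyset$.
\end{proof}

\bigskip
\noindent
{\it The syzygy bundle.} The space $W_I$ generates $\MO(d)$, and we set
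\[
\MS_I=\Ker\big(W_I\otimes\MO\longrightarrow\MO(d)\big).
\]
We call $I$ {\em dense} if $1,d-1\in I$, and if there is an integer $h$ with $d>(h+1)^2$ such that consecutive elements of $I\cup\{0,d\}$ differ by at most $h$.

\begin{Proposition}
\label{key}
Let $I$ be dense.
\begin{enumerate}
\item[(a)] The restriction map $W_I^*\to\Hom(\MS_I,\MO)$ is bijective.
\item[(b)] Let $E\not\cong\MO$ be a line bundle with $\deg E\leq0$. Then $\dim\Hom(\MS_I,E)\leq1$. Moreover, $\Hom(\MS_I,E)=0$ unless $E\cong\MO_F(-q)$ or $E\cong\MO_F(p-q)$ for some points $p,q\in F$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first describe generators of $\MS_I$. Write $[\mu]$ for a monomial $\mu$ regarded as a constant section of $W_I\otimes\MO$. The monomials (\ref{monomials}) form a cycle along the three sides of the triangle with corners $x^d,y^d,z^d$. To consecutive elements $i<j$ of $I\cup\{0,d\}$ belongs an edge on the side opposite to $x^d$, and with it the syzygy
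\[
\kappa_{ij}=z^{j-i}[y^{d-i}z^i]-y^{j-i}[y^{d-j}z^j]\in H^0(\MS_I(j-i)).
\]
These sections and their cyclic permutations will be called the {\em edge syzygies}.

Since $[x^d]+[y^d]+[z^d]=0$, the section $\kappa=z^d[y^d]-y^d[z^d]$ is invariant under cyclic permutation of $x,y,z$. It generates $\MS_\emptyset\cong\MO(-d)$, and we have an exact sequence
\begin{equation}
\label{sequence}
0\longrightarrow\MO(-d)\stackrel{\kappa}{\longrightarrow}\MS_I\longrightarrow(W_I/W_\emptyset)\otimes\MO\longrightarrow0.
\end{equation}
Summing over the edges of one side gives the telescoping identity
\begin{equation}
\label{telescope}
\kappa=\sum y^iz^{d-j}\kappa_{ij},
\end{equation}
and the other two sides give two more expressions for the same section $\kappa$.

Modulo the $\kappa_{ij}$, each $[y^{d-i}z^i]$ is a multiple of $[y^d]$ where $y\neq0$, and a multiple of $[z^d]$ where $z\neq0$. Hence the images of the edge syzygies generate the last term of (\ref{sequence}). By (\ref{telescope}), the edge syzygies generate $\MS_I$.

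(a) The map is injective because $\Hom(\MO(d),\MO)=0$. Let $\varphi\colon\MS_I\to\MO$ be a homomorphism. Its values on the edge syzygies are forms of degree at most $h$. By (\ref{telescope}), $\varphi(\kappa)$ is represented by a form $\sigma_x$ of degree $d$ in which $x$ occurs with exponent at most $h$. In the same way it is represented by forms $\sigma_y$ and $\sigma_z$ in which $y$, respectively $z$, occurs with exponent at most $h$.

These three forms differ by scalar multiples of $x^d+y^d+z^d$. So a monomial other than $x^d,y^d,z^d$ has the same coefficient in all of them. This coefficient is zero, since $d>3h$ and therefore one exponent of the monomial exceeds $h$. It follows that $\varphi(\kappa)$ is a linear combination of $y^d$ and $z^d$. After subtracting an element of $W_I^*$ we may assume that $\varphi(\kappa)=0$. Then (\ref{sequence}) shows that $\varphi$ is given by a linear form on $W_I/W_\emptyset$.

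(b) Let $0\neq\varphi\colon\MS_I\to E$, and choose $\theta$ as in Lemma~\ref{plane}(b). The value $s$ of $\varphi$ on an edge syzygy lies in $H^0(E(e))$ for some $e\leq h$. The product of $\theta^{-1}s$ with any form of degree $h-e$ is regular, and so $\theta^{-1}s$ is regular. Thus $\theta^{-1}\varphi$ maps $\MS_I$ to $\MO$. By (a) we get $\varphi=\theta c$ with $0\neq c\in W_I^*$.

The image of $c\colon\MS_I\to\MO$ is the ideal sheaf of the scheme-theoretic fibre over $[c]$ of the morphism defined by $W_I$. This morphism is a closed embedding, since $W_I$ contains $z^d,z^{d-1}x,z^{d-1}y$ and their cyclic permutations. Hence the image of $c$ is $\MO$ or $\MO_F(-q)$ for a point $q$. In the first case $\theta\in H^0(E)$, which is impossible. So $\theta\in H^0(E\otimes\MO_F(q))$, and $E$ has one of the two stated forms.

Since $F$ has genus at least two and is not hyperelliptic, $E$ determines $q$. The point $q$ determines both $c$ and $\theta$ up to scalars. Therefore $\dim\Hom(\MS_I,E)\leq1$.
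\end{proof}

\section{Abelian covers and their normal bundles}
\label{covers}

In this section we construct the curves. Let $\Lambda=\ZZ^Z$ be the group of divisors supported at the cusps. We fix a subgroup $M\subset\Lambda$ of divisors of degree zero such that
\begin{enumerate}
\item[(i)] $\Lambda/M$ is torsion-free, and $M$ contains $Z_x-Z_z$ and $Z_y-Z_z$;
\item[(ii)] the forms $\omega_m$ with $m\in M$ span $W_I$ for a dense set $I$.
\end{enumerate}
By (i) the map $M\otimes K\to K^Z$ is injective. So $m\mapsto\omega_m$ identifies $M\otimes K$ with $W_I$. We also fix an integer $n\geq1$ which is invertible in $K$.

\bigskip
\noindent
{\it The covers.} For $m\in M$ the function $u_m=\prod_p\ell_p^{m_p}$ on $F$ has divisor $dm$. By extracting roots for a basis of $M$, we find elements $f_m$ of an algebraic closure of $K(F)$ with
\[
f_m^{dn}=u_m\qquad\text{and}\qquad f_{m+m'}=f_mf_{m'}.
\]
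Let $C=C(M,n)$ be the smooth connected projective curve whose function field is generated over $K(F)$ by the $f_m$, and let $\pi\colon C\to F$ be the natural map. The function $u_m$ is a $dn$th power in $K(F)$ exactly when $m$ belongs to
\[
M_1=\{m\in M: m/n\text{ is a principal divisor on }F\}.
\]
By Kummer theory $\pi$ is a Galois cover with group $G=\Hom(M/M_1,K^*)$, the order of $G$ is invertible in $K$, and the eigenspaces of $G$ in $K(C)$ are the spaces $f_mK(F)$ with $m\in M/M_1$.

At a point over $p\in Z$, the valuation extending $\ord_p$ takes the value $m_p/n$ on $f_m$, and by (i) the case $m_p=1$ occurs. So $\pi$ has ramification index $n$ over each cusp, and it is unramified elsewhere. Let $D_p$ be the reduced fibre over $p$, and $D=\sum_{p\in Z}D_p$. Then
\begin{equation}
\label{split}
\dv f_m=\sum_{p\in Z}m_pD_p\qquad\text{and}\qquad\pi_*\MO_C\cong\bigoplus_{m\in M/M_1}\MO_F(\lfloor m/n\rfloor),
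\end{equation}
where the floor is taken coefficientwise. Moreover $\pi^*(\Omega_F(Z))=\Omega_C(D)$ and $\dlog f_m=\frac1n\pi^*\omega_m$. It follows that
\begin{equation}
\label{pullback}
\pi^*\MS_I=\Ker\big(M\otimes\MO_C\longrightarrow\Omega_C(D),\ m\mapsto\dlog f_m\big).
\end{equation}

\bigskip
\noindent
{\it Monomial embeddings.} Let $A$ be the set of all effective divisors in a coset of $M$ in $\Lambda$. This is a finite set. We call $A$ {\em admissible} if for any two distinct cusps $p,q$ there exist $a\in A$ with $a_p=a_q=0$ and a basis of $M$ such that
\begin{enumerate}
\item[($\alpha$)] $a+m\in A$ for each basis element $m$;
\item[($\beta$)] $(m_p,m_q)$ equals $(1,0)$ for one basis element, $(0,1)$ for another one, and $(0,0)$ for the rest.
\end{enumerate}
In this case the differences of the elements of $A$ generate $M$, and the differences of those with $a_p=0$ generate $M_p=\{m\in M:m_p=0\}$.

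By (\ref{split}), the divisors $\sum_pa_pD_p$ with $a\in A$ are linearly equivalent. They are the divisors of sections $z_a$ of one line bundle, which we normalize so that $z_a/z_{a'}=f_{a-a'}$.

\begin{Lemma}
\label{embedding}
Let $A$ be admissible and $r=|A|-1$. Then the sections $z_a$ define a closed embedding $C\subset\PP^r$. It is nondegenerate if no two elements of $A$ are congruent modulo $M_1$.
\end{Lemma}

\begin{proof}
Outside $D$ no $z_a$ vanishes, and on $D_p$ exactly those with $a_p>0$ vanish. By admissibility there are no base points, and the images of $C\setminus D$ and of the various $D_p$ are pairwise disjoint.

On $C\setminus D$ each $f_m$ is a Laurent monomial in the coordinates. This applies in particular to $x/z$ and $y/z$, which are scalar multiples of $f_{n(Z_x-Z_z)}$ and $f_{n(Z_y-Z_z)}$. Hence the map is unramified there, and two points with the same image are of the form $c$ and $\gamma c$ with $\gamma\in G$. As all $f_m$ take the same non-zero value at both points, $\gamma=1$.

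Now let $c\in D_p$. A quotient $z_a/z_{a'}$ with $a_p=1$ and $a'_p=0$ is a local parameter at $c$. Suppose that $c$ and $\gamma c$ have the same image. Then $\gamma$ is trivial on $M_p+M_1$. By (i) this group equals $\{m\in M:n\mid m_p\}$, which has index $n$ in $M$. So there are at most $n$ such $\gamma$. The stabilizer of $c$ has order $n$, and hence $\gamma c=c$.

Under the last hypothesis, the functions $z_a/z_{a'}$ for fixed $a'$ lie in distinct eigenspaces of $G$. So they are linearly independent.
\end{proof}

\bigskip
\noindent
{\it Normal vector fields.} From now on $A$ is admissible. Fix $a^0\in A$, and let $\Aff\subseteq K^A$ be the space of {\em affine functions} $a\mapsto c_0+c(a-a^0)$, where $c_0\in K$ and $c\in\Hom(M,K)$. We call $c$ the {\em linear part}.

A vector $v\in K(C)^A$ defines the rational vector field $\sum_av_az_a\,\partial/\partial z_a$ along $C$. In this way the rational sections of $N_C$ are the vectors $v$ modulo the $K(C)$-span of $(1,\ldots,1)$ and of the tangent vector $\tau$ with
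\[
\tau_a=\frac{\dlog f_{a-a^0}}{dt}.
\]
Here $t$ is a local parameter at any point of $C$. By the Euler sequence, a rational section is regular at $c\in C$ if and only if it has a representative $v$ with
\begin{equation}
\label{regular}
\ord_cv_a\geq-\ord_cz_a\qquad\text{for all }a\in A.
\end{equation}
Both $(1,\ldots,1)$ and $\tau$ belong to $\Aff\otimes K(C)$. Thus each $\psi\in H^0(N_C)$ has a well-defined image
\[
\overline\psi\in(K^A/\Aff)\otimes K(C).
\]
The group $G$ acts diagonally on $\PP^r$ and fixes the fields $z_a\,\partial/\partial z_a$. So the map $\psi\mapsto\overline\psi$ is $G$-equivariant, where $G$ acts on the target through $K(C)$.

\begin{Proposition}
\label{normal}
There is an injective linear map
\[
\{\psi\in H^0(N_C):\overline\psi=0\}\longrightarrow\bigoplus_{m\in M/M_1}\Hom\big(\MS_I,\MO_F(\lfloor m/n\rfloor)\big).
\]
It maps the sections induced by diagonal matrices onto the summand for $m=0$.
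\end{Proposition}

\begin{proof}
Let $\overline\psi=0$. Each representative $v$ of $\psi$ is affine, with a linear part $\dot v\in\Hom(M,K(C))$. By (\ref{pullback}), the restriction of $\dot v$ to $\pi^*\MS_I$ does not depend on the representative, and it vanishes only if $\psi=0$. We show that this restriction is regular at each point $c$. Choose $v$ as in (\ref{regular}).

If $c\notin D$, then all $v_a$ are regular at $c$, and so is $\dot v$. Let $c\in D_p$. Then $v_a$ is regular if $a_p=0$, and it has at most a simple pole if $a_p=1$. Hence $\dot v$ is regular on $M_p$ and has at most a simple pole on $M$. Its polar part is therefore a scalar multiple of $m\mapsto m_p/t$, where $t$ is a local parameter at $c$. The latter is the polar part of $\dot\tau$. So $\dot v$ becomes regular after we subtract a scalar multiple of $\dot\tau$.

We have obtained an injection into $\Hom(\pi^*\MS_I,\MO_C)=\Hom(\MS_I,\pi_*\MO_C)$, and we apply (\ref{split}). The diagonal matrices which occur are the constant vectors $v\in\Aff$. Their linear parts fill $\Hom(M,K)=W_I^*$, which is the summand for $m=0$ by Proposition~\ref{key}(a).
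\end{proof}

The following lemma will be used to remove $\overline\psi$. It is the counterpart of the connectedness criterion in \cite[Section 1]{ABHL}. Piecewise affine functions of this kind also appear in Altmann's description of $T^1$ for toric singularities \cite{A}.

\begin{Lemma}
\label{glue}
Assume that for any three distinct cusps $p,q,s$ some element of $M$ has the coefficients $1,0,0$ at $p,q,s$. Let $m\in M$, and set
\[
S=\{p\in Z:m_p<0\},\qquad A_p=\{a\in A:a_p+m_p<0\}\quad(p\in S).
\]
If $e\in K^A$ agrees on each $A_p$ with an affine function $\lambda_p$, then it agrees on $\bigcup_{p\in S}A_p$ with an affine function.
\end{Lemma}

\begin{proof}
We may assume that $|S|\geq2$. For distinct $p,q\in S$ the function $\lambda_p-\lambda_q$ vanishes on all $a\in A$ with $a_p=a_q=0$. By admissibility there are unique scalars $c_{pq}$ such that
\[
\lambda_p(a)-\lambda_q(a)=c_{pq}a_p-c_{qp}a_q\qquad\text{for all }a\in A.
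\]
If $m_p\leq-2$, then $A_p\cap A_q$ contains an element with $(a_p,a_q)=(1,0)$, and so $c_{pq}=0$.

For distinct $p,q,s\in S$ we add the identities for $(p,q)$, $(q,s)$ and $(s,p)$, and evaluate the linear part at an element with coefficients $1,0,0$. This gives $c_{pq}=c_{ps}$. Hence $c_p=c_{pq}$ does not depend on $q$, and the affine function $\lambda(a)=\lambda_p(a)-c_pa_p$ does not depend on $p$. For $a\in A_p$ we have $a_p=0$ or $c_p=0$. Thus $\lambda=e$ on $A_p$.
\end{proof}

\section{Rigidity of curves}
\label{rigid}

We now apply the results of Section~\ref{covers} to two lattices $M$. First we record two standard facts.

\begin{Lemma}
\label{orbit}
Let $C\subset\PP^r$ be a smooth connected nondegenerate curve of genus at least two.
\begin{enumerate}
\item[(a)] The linear vector fields induce a subspace of $H^0(N_C)$ of dimension $(r+1)^2-1$.
\item[(b)] If $C$ is infinitesimally rigid, then the Hilbert scheme is smooth at $C$, and $C$ is rigid.
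\end{enumerate}
\end{Lemma}

\begin{proof}
(a) A linear vector field tangent to $C$ vanishes on $C$, because $H^0(T_C)=0$. Then $C$ lies in one eigenspace of the corresponding matrix, which is therefore scalar.

(b) By (a) the orbit of $C$ has dimension $(r+1)^2-1$. This is also the dimension of the tangent space $H^0(N_C)$ of the Hilbert scheme. Both assertions follow.
\end{proof}

\bigskip
\noindent
{\it Unramified covers.} The simplest choice is to let $M$ be as large as possible.

\begin{Theorem}
\label{main}
Let $d\geq5$ with $d\binom d2\neq0$ in $K$. Let $M$ be the group of all divisors of degree zero supported at the cusps, and let $C=C(M,1)$. Then the fibres over the cusps embed $C$ as a nondegenerate curve in $\PP^{3d-1}$, of degree $|G|$ and genus $1+|G|\,d(d-3)/2$. This curve is infinitesimally rigid.
\end{Theorem}

\begin{proof}
Condition (i) is clear. By Lemma~\ref{forms}, and since $M$ has rank $3d-1$, condition (ii) holds with $I=\{1,\ldots,d-1\}$. This set is dense, with $h=1$.

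Let $A$ be the set of effective divisors of degree one in $\Lambda$, that is, the set of cusps. It is admissible: given $p$ and $q$, take for $a$ a third cusp, and use the basis consisting of the $s-a$ with $s\in Z\setminus\{a\}$. Distinct cusps are not linearly equivalent. So Lemma~\ref{embedding} gives a nondegenerate embedding in $\PP^{3d-1}$. As $\pi$ is unramified, the degree and the genus are as stated.

Each function on $A$ is affine. Hence Proposition~\ref{normal} yields
\[
\dim H^0(N_C)\leq\sum_{m\in M/M_1}\dim\Hom(\MS_I,\MO_F(m)).
\]
The line bundles in this sum have degree zero and are pairwise non-isomorphic. By Proposition~\ref{key}, the trivial bundle contributes $3d-1$. Any other bundle contributes at most $1$, and it contributes only if $m\sim p-q$ for two distinct points $p,q$ of $F$. In this case $dp\sim dq$, since $dm$ is principal, and so $p$ and $q$ are cusps by Lemma~\ref{flex}. Therefore
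\[
\dim H^0(N_C)\leq(3d-1)+3d(3d-1)=(3d)^2-1.
\]
The assertion now follows from Lemma~\ref{orbit}(a).
\end{proof}

\begin{Example}{\em
Let $K=\mathbb C$ and let $d$ be odd. By Rohrlich's theorem \cite{R}, the group $M/M_1$ of divisor classes of degree zero supported at the cusps is isomorphic to $(\ZZ/d\ZZ)^{3d-7}$. For $d=5$ we obtain a rigid curve of degree $5^8$ and genus $5^9+1$ in $\PP^{14}$.}
\end{Example}

\bigskip
\noindent
{\it Ramified covers.} To obtain infinitely many rigid curves in one projective space we let $n$ grow. For the lattice of Theorem~\ref{main}, the bundles $\MO_F(-q)$ then occur in (\ref{split}). We avoid them by passing to a smaller lattice.

Let $d=d_1d_2$, where $d_1,d_2\geq4$ are coprime and invertible in $K$. Let $F_i$ be the Fermat curve of degree $d_i$, and let $\rho_i\colon F\to F_i$ raise the coordinates to the power $d/d_i$. Since $d_1$ and $d_2$ are coprime, the map $(\rho_1,\rho_2)$ is injective on points. In particular, we can arrange each of the sets $Z_x,Z_y,Z_z$ in a $d_1\times d_2$ array whose rows are fibres of $\rho_1$ and whose columns are fibres of $\rho_2$. An element of $\Lambda$ is then a triple of integer matrices.

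For the rest of this section, $M$ is the group of divisors of degree zero such that, in each of the three matrices, all rows have the same sum and all columns have the same sum.

\begin{Lemma}
\label{lattice}
The group $M$ satisfies {\em (i)}, {\em (ii)} and the assumption of Lemma~\ref{glue}. For all large integers $b$, the set $A$ of effective divisors in $4bZ+M$ is admissible.
\end{Lemma}

\begin{proof}
Condition (i) is clear. Let $I$ consist of the integers $0<i<d$ which are divisible neither by $d_1$ nor by $d_2$. It is dense, with $h=3$, since $d\geq20$. If $0<i<d$ and $d_2\mid i$, then $\varepsilon_p^i$ is constant on the rows and has sum zero on each column. If $d_1\mid i$, the same holds with rows and columns exchanged. By Lemma~\ref{forms}, $\omega_m\in W_I$ for all $m\in M$. Now (ii) follows, because
\[
\operatorname{rank}M=3(d_1-1)(d_2-1)+2=\dim W_I.
\]

Given a cusp $p$, choose a second row and a second column of its array. The divisor which has the coefficients
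$\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$
on the resulting $2\times2$ subarray, with $1$ at $p$, and which is zero elsewhere, belongs to $M$. We call it a {\em move at $p$}. As $d_1,d_2\geq4$, there is a move at $p$ avoiding any two other given cusps. This is the assumption of Lemma~\ref{glue}. It also shows that for $p\neq q$ there is a basis of $M$ satisfying ($\beta$).

In the array of $p$, choose two rows and two columns containing neither $p$ nor $q$, and let $T_p$ be the sum of the four corresponding moves at $p$. Its coefficients are $4$ at $p$, $0$ at $q$, and at most $1$ elsewhere. Define $T_q$ in the same way. The divisor $a=b(4Z-T_p-T_q)$ has $a_p=a_q=0$, and its other coefficients are at least $2b$. So ($\alpha$) holds for large $b$.
\end{proof}

\begin{Lemma}
\label{vanish}
For each $n$ and each $m\in M\setminus M_1$ we have $\Hom(\MS_I,\MO_F(\lfloor m/n\rfloor))=0$.
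\end{Lemma}

\begin{proof}
Write $m/n=\alpha-\beta$, where $\beta=-\lfloor m/n\rfloor\in\Lambda$ and $0\leq\alpha_p<1$ for all $p$. Then $\deg\beta=\deg\alpha\geq0$. If $\deg\beta\geq2$, the assertion follows from Proposition~\ref{key}(b).

Suppose that $\deg\beta=1$. Then for one of the three matrices of $\beta$ the sum of the entries is not divisible by $d_1$, so two of its row sums are different. Since $\alpha-\beta\in M\otimes\QQ$, the corresponding row sums of $\alpha$ differ by a non-zero integer. As $\alpha\geq0$ and $\deg\alpha=1$, it follows that $\alpha$ is supported in a single row. Likewise it is supported in a single column. Thus $\alpha_p=1$ for some $p$, a contradiction.

Finally suppose that $\deg\beta=0$. Then $\alpha=0$, so that $m/n$ belongs to $M$, and it is not principal. By Proposition~\ref{key}(b) it remains to exclude that $m/n\sim p-q$ with $p\neq q$. By the definition of $M$, the push-forward of $m/n$ to $F_i$ is an integer combination, of degree zero, of the divisors cut out by the three coordinate lines. Hence it is principal, and $\rho_i(p)\sim\rho_i(q)$. Since $F_i$ has positive genus, $\rho_i(p)=\rho_i(q)$ for $i=1,2$. Therefore $p=q$.
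\end{proof}

\begin{Theorem}
\label{infinite}
Let $M$ be as above, let $A$ be an admissible set, and let $r=|A|-1$. For all sufficiently large $n$ which are invertible in $K$, the curve $C(M,n)\subset\PP^r$ is nondegenerate and infinitesimally rigid. Its genus tends to infinity with $n$.
\end{Theorem}

\begin{proof}
Let $B$ be the largest coefficient of an element of $A$, and let $\MB$ be the finite set of divisors of degree zero in $\Lambda$ whose coefficients are all at least $-B$. Recall that $\Lambda/M$ is free. We take $n>3dB$ so large that
\begin{enumerate}
\item[(1)] no two elements of $\MB$ are congruent modulo $n\Lambda$;
\item[(2)] no element of $\MB\setminus M$ belongs to $M+n\Lambda$.
\end{enumerate}
Let $C=C(M,n)$. The differences of elements of $A$ lie in $\MB$, and $M_1\subseteq n\Lambda$. So $C$ is nondegenerate by (1) and Lemma~\ref{embedding}. Its genus is greater than $n$, since $\deg\pi\geq n$ and $F$ has genus at least two.

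The space $H^0(N_C)$ is spanned by eigenvectors of $G$. Let $\psi$ be one of them. We show in three steps that it is induced by a linear vector field.

\medskip
{\em Step 1: $\overline\psi=\overline e\otimes f_m$ for some $m\in M$ and $e\in K^A$, where $\overline e$ is the class of $e$ modulo $\Aff$.}

Let $g$ be a non-zero coordinate of $\overline\psi$ with respect to a basis of $K^A/\Aff$. By (\ref{regular}), the function $g$ is regular outside $D$ and has poles of order at most $B$ on $D$. Being an eigenfunction, it is of the form $f_{m'}w$ with $m'\in M$ and $w\in K(F)$. Its divisor is the pull-back of the $\QQ$-divisor $m'/n+\dv w$.

This $\QQ$-divisor has degree zero. Its coefficients are at least $-B/n$ at the cusps, and they are non-negative integers elsewhere. Since $3dB<n$, it is supported at the cusps. Thus $m=m'+n\dv w$ belongs to $\MB$, and then to $M$ by (2). So $g$ has the same divisor as $f_m$, and it is a scalar multiple of $f_m$. All coordinates of $\overline\psi$ lie in the same eigenspace. By (1) they lead to the same $m$.

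\medskip
{\em Step 2: $e$ agrees with an affine function on each set $A_p$ of Lemma~\ref{glue}.}

Choose $c\in D_p$ and a representative $v$ of $\psi$ satisfying (\ref{regular}). Then $v=f_m(e-\lambda)$ with $\lambda\in\Aff\otimes K(C)$. For $a\in A_p$ we get
\[
\ord_c\big(e(a)-\lambda(a)\big)\geq-a_p-m_p>0.
\]
Expand $\lambda$ as a Laurent series in a local parameter at $c$. Its constant term is an element of $\Aff$ which agrees with $e$ on $A_p$.

\medskip
{\em Step 3: Conclusion.}

By Lemma~\ref{glue} we may assume that $e$ vanishes on all $A_p$. Then $a+m\in A$ whenever $e(a)\neq0$. Hence
\[
\sum_{e(a)\neq0}e(a)\,z_{a+m}\,\partial/\partial z_a
\]
is a linear vector field, and it is represented by $f_me$. After subtracting it we have $\overline\psi=0$. By Proposition~\ref{normal} and Lemma~\ref{vanish}, the section $\psi$ is then induced by a diagonal matrix.
\end{proof}

\begin{Corollary}
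\label{final}
Let $K$ be an algebraically closed field.
\begin{enumerate}
\item[(a)] If $K$ has characteristic zero, then $\PP^r$ contains a rigid nondegenerate curve of positive genus for each $r\geq14$ with $r\equiv2\pmod3$.
\item[(b)] In any characteristic there are infinitely many $r$ such that $\PP^r$ contains rigid nondegenerate curves of arbitrarily large genus.
\end{enumerate}
The orbit closure of each of the curves constructed here is a generically reduced component of the Hilbert scheme, of dimension $(r+1)^2-1$, which is rigid in moduli.
\end{Corollary}

\begin{proof}
Part (a) follows from Theorem~\ref{main} and Lemma~\ref{orbit}. For (b), let $d_1,d_2\geq5$ be distinct primes different from the characteristic, and apply Theorem~\ref{infinite} to the sets $A$ of Lemma~\ref{lattice}. Their cardinality tends to infinity with $b$. The last statement follows from Lemma~\ref{orbit}.
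\end{proof}

\end{document}
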